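\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\mf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Uniform and typical $L^\infty$ bounds]{Uniform and typical $L^\infty$ bounds for holomorphic modular forms on compact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalized holomorphic Hecke eigenform of weight $k$ for the unit group of a maximal order in a quaternion division algebra of discriminant $D$. We prove
\[ \|f\|_\infty\ll_\ep D^{\frac14+\ep}k^{\frac14-\frac1{16000}}, \]
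with a constant independent of the surface. For fixed $D$ we also prove a sharp sixth moment bound at every point, on average over the weight. It gives $\|f\|_\infty\le k^{1/6+\ep}$ for almost all eigenforms.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about a Hecke eigenform is how large it can be at a single point. For a holomorphic form $f$ of weight $k$ on $\Gamma\backslash\mf H$ put
\[ \|f\|_\infty=\sup_{z=x+iy\in\mf H}y^{k/2}|f(z)|. \]
We normalize $f$ to have $L^2$ norm one for the invariant probability measure. For the modular group, Xia \cite{xia} showed that eigenforms satisfy $\|f\|_\infty=k^{1/4+o(1)}$, the lower bound coming from the cusp. On a compact quotient one expects $\|f\|_\infty\ll k^\ep$, as Iwaniec and Sarnak \cite{is} conjectured in the analogous case of Maass forms.

From now on $\Gamma$ is the group of norm one units of a maximal order in an indefinite quaternion division algebra over $\mf Q$ of discriminant $D$. The convexity bound is $k^{1/2}$. Das and Sengupta \cite{ds} were the first to beat it, obtaining $\|f\|_\infty\ll_\Gamma k^{1/2-2/131+\ep}$ by amplification. Khayutin and Steiner \cite{ks} reached $k^{1/4+\ep}$ through a sharp bound for the fourth moment. Khayutin, Nelson and Steiner \cite{kns} then proved the uniform estimate
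\begin{equation}\label{KNS}
\|f\|_\infty\ll_\ep(kD)^{1/4+\ep}.
\end{equation}
We improve on this in two ways. The first is a power saving in the weight that holds on all these surfaces at once, at no cost in $D$.

\begin{thm}\label{thm1}
Let $f$ be a normalized Hecke eigenform of even weight $k\ge2$ for $\Gamma$. Then for every $\ep>0$,
\[ \|f\|_\infty\ll_\ep D^{\frac14+\ep}\,k^{\frac14-\frac1{16000}}. \]
The implied constant depends only on $\ep$.
\end{thm}

Thus $\|f\|_\infty\ll(kD)^{1/4-\delta}$ for some $\delta>0$ whenever $k$ exceeds a fixed positive power of $D$. The second improvement lowers the exponent to $1/6$ for almost all forms. Let $\mc B_k$ be an orthonormal Hecke basis in weight $k$, so that the weights $K\le k\le2K$ contain $\asymp K^2$ forms.

\begin{thm}\label{thm2}
Fix $\Gamma$. Uniformly in $z\in\mf H$,
\begin{equation}\label{sixth}
\sum_{K\le k\le2K}\ \sum_{f\in\mc B_k}|y^{k/2}f(z)|^6\ll_{\Gamma,\ep}K^{2+\ep}.
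\end{equation}
Consequently, for every $\delta>0$, all but $O(K^{2-6\delta+\ep})$ of these forms satisfy
\[ \|f\|_\infty\le k^{\frac16+\delta}. \]
\end{thm}

The bound \eqref{sixth} is sharp up to $K^\ep$, since $\|f\|_6\ge1$. It is an analogue, valid at every point, of Young's sixth moment of $L$-functions at special points \cite{yo}. Neither theorem reaches the conjectured $k^\ep$.

As in \cite{ks,kns}, we start from the theta series of the Bergman kernel, which leads to pairs of quaternions of equal norm. We regard such pairs as isotropic vectors in unimodular lattices of signature $(4,4)$, a space of lattices that does not depend on $D$. The fourth moment then becomes a Fourier coefficient along a long circle in this space. Theorem~\ref{thm2} follows from Parseval's identity and a mean square bound for a height function, in the spirit of \cite{emm}.

For Theorem~\ref{thm1} we amplify the fourth moment, as Duke, Friedlander and Iwaniec \cite{dfi} did for $L$-functions. This requires cancellation on each circle. For $SL(2,\mf R)$ itself, such cancellation was obtained by Venkatesh \cite{ve} from equidistribution. We use a covering argument on six scales instead. Its first step combines Ratner's shearing \cite{ra} with a large sieve over short arcs, as in \cite{bi}. Its second step is the principle that two points determine a line, as in Drury's X-ray estimate \cite{dr}. The resulting recursion resembles the entropy argument of Margulis and Tomanov \cite{mt}.

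\section{Notation and setup}

Unless stated otherwise, implied constants depend at most on $\ep$, whose value may change from line to line.

\subsection{Quaternion algebras and orders}
See \cite{vo} for the standard facts used here. Let $A$ be the algebra, $N$ its norm, $R$ the maximal order, and $R(n)=\{\gamma\in R:N(\gamma)=n\}$. Then $\Gamma=R(1)$ has covolume $\pi\varphi(D)/3$, the set $R(-1)$ is nonempty, and $|R(n)/\Gamma|\ll|n|^{1+\ep}$. For $d\mid D$ put
\[ R^{(d)}=d^{-1}\{\gamma\in R:d\mid N(\gamma)\}. \]
The lattice $R^{(D)}$ is dual to $R$ under the trace form, and $R^{(D)}/R=\bigoplus_{p\mid D}R^{(p)}/R$. Each summand is a line over the residue field $\mf F_{p^2}$ of $R$ at $p$, on which $pN\bmod p$ is a nonzero multiple of the norm form.

We conjugate the embedding $A\subset M_2(\mf R)$ so that the point under study is $i$. All estimates are uniform in this conjugation. Identify $i$ with $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and put $\mf j=\operatorname{diag}(1,-1)$. Every real matrix is uniquely $\gamma=\alpha+\beta\mf j$ with $\alpha,\beta\in\mf C$. We have $\mf j\alpha=\bar\alpha\mf j$ and $N(\gamma)=|\alpha|^2-|\beta|^2$. Put $\|\gamma\|^2=|\alpha|^2+|\beta|^2$; then $R$ has covolume $D/4$.

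Nonzero elements of $R$ have $\|\gamma\|\ge1$. Hence for $U\ge1$,
\begin{equation}\label{count1}
\#\{\gamma\in R:|N(\gamma)|\le U,\ \min(|\alpha|,|\beta|)\ll1\}\ll U.
\end{equation}
The set $\{h\in SL(2,\mf R):|\beta(h)|^2\le u\}$ has Haar measure proportional to $u$. Unfolding therefore gives, for $n\ne0$ and the probability measure $dh$,
\begin{equation}\label{unfold}
\int_{SL(2,\mf R)/\Gamma}\#\{\gamma\in hR(n):\min(|\alpha|,|\beta|)^2\le B\}\,dh\ll|n|^\ep B.
\end{equation}
We also need the second moment count \cite[Lemma~3.6]{kns}, which is restated in \cite[\S3]{st}. Multiplying the lattice $R^{(e)}$ considered there by $e$, it reads as follows.

\begin{lem}\label{count2}
Let $e\mid D$, $U\ge1$ and $B>0$. The number of pairs of nonzero $\gamma_1,\gamma_2\in R$ with $N(\gamma_1)=N(\gamma_2)\equiv0\pmod e$, $\|\gamma_i\|^2\le U$ and $|\beta(\gamma_i)|^2\le B$ is
\[ \ll(DU)^\ep\,\frac Ue\Big(1+\frac BD\Big)^2. \]
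\end{lem}

\subsection{Hecke operators}
Let $k\ge4$ be even. For $f\in\mc B_k$ and $\det h>0$ put $F(h)=(f|_kh)(i)$, with the slash operator invariant under scalars. The real eigenvalues $\lambda_f(n)$ are defined by
\[ \sum_{\gamma\in\Gamma\backslash R(n)}F(\gamma h)=\sqrt n\,\lambda_f(n)F(h)\qquad(n\ge1). \]
By the Jacquet--Langlands correspondence \cite{jl}, the series $g_f=\sum\lambda_f(n)n^{(k-1)/2}e^{2\pi in\tau}$ are the distinct newforms of weight $k$ and level $D$. Deligne's bound gives $\lambda_f(n)\ll n^\ep$. For $d\mid D$ we have $\lambda_f(dn)=\lambda_f(d)\lambda_f(n)$, and the Atkin--Lehner involution $W_d$ multiplies $g_f$ by $\mu(d)\sqrt d\,\lambda_f(d)=\pm1$. Put $\omega(t)=(1+t)^{-10}$.

\begin{lem}\label{orth}
There are functions $V_k$ with $|V_k(\nu)|+k|V_{k+2}(\nu)-V_k(\nu)|\ll\omega(\nu/k)$, and numbers $\Omega_f\gg(kD)^{1-\ep}$, such that for $f,f'\in\mc B_k$,
\[ \sum_{d\mid D}\sum_{n\ge1}d\,\lambda_f(dn)\lambda_{f'}(dn)V_k(n/d)=\delta_{f,f'}\,\Omega_f. \]
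\end{lem}

\begin{proof}
Let $\psi(y)=\sum_{m\ne0}(2\pi m^2/y-1)e^{-\pi m^2/y}$. Poisson summation shows that $\psi(y)$ and $y\psi'(y)$ are $O(\min(1,y^{10}))$. On $\mf R^2$ the function $(2\pi|v|^2-1)e^{-\pi|v|^2}$ is minus its Fourier transform, so its sum over a lattice of covolume one vanishes. Separating the term $v=0$ gives
\[ \sum_{\gamma\in\Gamma_\infty\backslash SL(2,\mf Z)}\psi(\operatorname{Im}\gamma\tau)=1. \]
Insert this in the Petersson product $\langle g_f,g_{f'}\rangle$ and unfold. The cusp of width $d$ contributes
\[ \int_0^\infty\int_0^1(g_f|W_d)\overline{(g_{f'}|W_d)}\,\psi(dy)\,y^{k-2}\,dx\,dy. \]
We obtain the identity with $\Omega_f=(4\pi)^{k-1}\langle g_f,g_f\rangle/\Gamma(k-1)$ and
\[ V_k(\nu)=\frac1{\Gamma(k-1)}\int_0^\infty\psi\Big(\frac t{4\pi\nu}\Big)t^{k-2}e^{-t}\,dt. \]
Integration by parts shows that $(k-1)(V_{k+1}-V_k)$ is the same integral with $y\psi'(y)$ in place of $\psi$. This proves the bounds for $V_k$. By Rankin--Selberg theory, $\Omega_f=(kD)^{1+o(1)}L(1,\operatorname{Ad}g_f)$, and $L(1,\operatorname{Ad}g_f)\gg(kD)^{-\ep}$ by \cite{hl}.
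\end{proof}

\subsection{The Bergman kernel}
Put $v_k=(k-1)\varphi(D)/24$. For $h,h'\in SL(2,\mf R)$ the Bergman kernel is
\[ \sum_{f\in\mc B_k}F(h')\overline{F(h^{-1})}=v_k\sum_{\gamma\in\Gamma}\alpha(h\gamma h')^{-k}. \]
It gives the convexity bound $\|g\|_\infty^2\ll_\Gamma k\|g\|_2^2$ for every form $g$ of weight $k$.

Fix $\iota\in R(-1)$. The map $F(h)\mapsto\overline{F(\iota h\mf j)}$ is an antilinear isometry on forms of weight $k$, and it commutes with the Hecke operators. By multiplicity one, $|F(\iota\mf j)|=|F(1)|=|f(i)|$. Apply the $n$th Hecke operator in $h'$ and set $h'=\iota\mf j$. Since $\alpha(\gamma\mf j)=\beta(\gamma)$, we find
\begin{equation}\label{berg}
\sum_{f\in\mc B_k}\lambda_f(n)F(\iota\mf j)\overline{F(h^{-1})}=v_k\frac{r_h(n)}{\sqrt n},\qquad
r_h(n)=\sum_{\gamma\in hR(-n)}\Big(\frac{\sqrt n}{\beta(\gamma)}\Big)^k.
\end{equation}

\subsection{Lattices of signature $(4,4)$}
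For $w=(\gamma_1,\gamma_2)\in M_2(\mf R)^2$, write $\gamma_i=\alpha_i+\beta_i\mf j$ and put
\[ q(w)=N(\gamma_1)-N(\gamma_2),\qquad\|w\|^2=\|\gamma_1\|^2+\|\gamma_2\|^2. \]
Define $\xi,\zeta$ by $\beta_1=(\zeta+i\xi)/\sqrt2$ and $\beta_2=(\zeta-i\xi)/\sqrt2$, so that $|\beta_2|^2-|\beta_1|^2=2\operatorname{Im}(\xi\bar\zeta)$. Letting $SL(2,\mf R)$ act on the column $(\xi,\zeta)$ and fix $\alpha_1,\alpha_2$, we obtain a subgroup $H\subset O(q)$. In $H$ put
\[ \mf a(T)=\begin{pmatrix}T&0\\0&T^{-1}\end{pmatrix},\quad
\mf u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\quad
\mf o(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}. \]
The rotation $\mf o(\theta)$ sends $(\beta_1,\beta_2)$ to $(e^{i\theta}\beta_1,e^{-i\theta}\beta_2)$.

Write $\nu=-N(\gamma_1)$ and $\vartheta=\arg(\beta_1\bar\beta_2)\in(-\pi,\pi]$, and let $\mc N=\{w:q(w)=0,\ \nu>0\}$. For $d\mid D$ we have
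\begin{equation}\label{pairs}
r_{h_1}(dn)\overline{r_{h_2}(dn)}=\sum_{\substack{w\in\mc N\cap(h_1R^{(d)}\oplus h_2R^{(d)})\\ \nu=n/d}}\Big(\frac\nu{\beta_1\bar\beta_2}\Big)^k.
\end{equation}

Let $\mc X$ be the space of even unimodular lattices for $q$. It is a single $O(q)$-orbit. Let $\kappa=(\kappa_p)_{p\mid D}$ run over the $\prod(p+1)\ll D^{1+\ep}$ tuples of norm one elements $\kappa_p\in\mf F_{p^2}$. For $h_1,h_2\in SL(2,\mf R)$ put
\[ x(h_1,h_2,\kappa)=\{(h_1\gamma_1,h_2\gamma_2):\gamma_i\in R^{(D)},\ \gamma_2\equiv\kappa\gamma_1\bmod R\}. \]
The form $q$ is integral on this lattice, which contains $h_1R\oplus h_2R$ with index $D^2$. Hence it belongs to $\mc X$. If $N(\gamma_1)=N(\gamma_2)$, the congruence at $p$ holds for all $p+1$ values of $\kappa_p$ when $\gamma_1$ is $p$-integral, and for exactly one otherwise. So for $\Psi$ supported on $\mc N$,
\begin{equation}\label{glue}
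\sum_\kappa\ \sum_{w\in x(h_1,h_2,\kappa)}\Psi(w)=\sum_{d\mid D}\frac Dd\sum_{w\in h_1R^{(d)}\oplus h_2R^{(d)}}\Psi(w).
\end{equation}

Define the \emph{height} of $x\in\mc X$ by
\[ \hgt(x)=\sum_{w\in x}(1+\|w\|^2)^{-5}\ge1. \]
Its derivatives along $O(q)$ of any fixed order are $O(\hgt(x))$. The word \emph{bounded} will mean bounded by an absolute constant. A bounded element of $O(q)$ changes the height by a bounded factor.

\begin{lem}\label{red}
Let $x\in\mc X$.
\begin{enumerate}
\item[(a)] The number of $w\in x$ with $\|w\|\le\rho$ is $O(\rho^8\hgt(x))$ for $\rho\ge1$. For $\rho\le1$ it is $O(\rho^2\hgt(x))$, unless these vectors are collinear.
\item[(b)] $x$ has a totally isotropic sublattice of rank $4$ and covolume $O(1/\hgt(x))$.
\item[(c)] For any $x'$, there are $O(\hgt(x)^6)$ bounded $g\in O(q)$ with $gx=x'$.
\item[(d)] For $Y\ge2$, every lattice of height $O(Y)$ is a bounded translate of one of $O(\log^4Y)$ lattices of height $O(Y)$.
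\end{enumerate}
\end{lem}

\begin{proof}
Fix a basis $e_{\pm1},\dots,e_{\pm4}$ of isotropic vectors with $\langle e_i,e_j\rangle=\delta_{i,-j}$, for the bilinear form of $q$. By reduction theory for the split orthogonal group \cite{bo}, $x$ has a basis $t_i^{\mp1}g_0e_{\pm i}$ with $t_i\ge1$ and $g_0\in O(q)$ bounded. Thus $\hgt(x)\asymp t_1t_2t_3t_4$, and (a), (b), (d) follow.

For (c), cover the bounded set by $O(1)$ small pieces. It then suffices to count the $g$ near the identity with $gx=x$. Such a $g$ is determined by $g-g^{-1}$, hence by the alternating integral form $\langle(g-g^{-1})w,w'\rangle$ on $x$. In the above basis its entries are $O(t_i^{\pm1}t_j^{\pm1})$. This leaves $\ll\prod_{i<j}\max(t_i,t_j)^2\ll\hgt(x)^6$ choices.
\end{proof}

\section{Estimation of the height}

Consider a totally isotropic subspace $W$ of rank $4$ that is rational for $x=x(h_1,h_2,\kappa)$. As $A$ is anisotropic, $W$ is spanned by the vectors $(h_1\gamma,h_2\sigma_0\gamma)$ for an isometry $\sigma_0$ of $(A,N)$. Such an isometry has the form
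\[ \sigma_0\gamma=a_0\gamma b_0/n\qquad\text{or}\qquad\sigma_0\gamma=a_0\bar\gamma b_0/n, \]
where $a_0,b_0\in R(n)$ and no prime divides both $a_0$ and $b_0$. So $W$ is the graph of $\sigma\gamma=a\gamma b/n$ or $\sigma\gamma=a\bar\gamma b/n$, where respectively
\begin{equation}\label{ab}
(a,b)=(h_2a_0\bar h_1,\,b_0)\qquad\text{or}\qquad(a,b)=(h_2a_0,\,h_1b_0).
\end{equation}
Put $e=(n,D)$ and $B=|\beta(a)|^2+|\beta(b)|^2$. For $T\ge1$, let $\Delta_W(\theta)$ be the covolume of $\mf a(T)\mf o(\theta)(W\cap x)$.

\begin{lem}\label{covol}
There are integers $1\le I_\kappa\le D^2/e$, depending on $\sigma_0$, with $\sum_\kappa I_\kappa\ll D^{2+\ep}$ and
\[ \Delta_W(\theta)\gg\frac D{eI_\kappa}\Big(B+\frac{|n|}{T^2}\Big),\qquad
\int_0^{2\pi}\frac{d\theta}{\Delta_W(\theta)}\ll\frac{eI_\kappa}{D(|n|+B)}. \]
\end{lem}

\begin{proof}
Let $p\nmid D$ and $p^v\,\|\,n$. One of $a_0,b_0$ has elementary divisors $1,p^v$, and the other has $p^i,p^{v-i}$. So $\sigma_0$ has elementary divisors $p^{\pm i},p^{\pm(v-i)}$ at $p$. If $p\mid D$, then $p^2\nmid n$ and $\sigma_0$ preserves $R\otimes\mf Z_p$. Hence $R\cap\sigma_0^{-1}R$ has index $|n|/e$ in $R$.

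Let $I_\kappa$ be the index of $W\cap(h_1R\oplus h_2R)$ in $W\cap x$. Its $p$-part is the number of solutions of $\sigma_0\gamma=\kappa_p\gamma$ in $R^{(p)}/R$. Quaternion conjugation acts on this quotient as $-1$. Thus $\sigma_0$ acts $\mf F_{p^2}$-linearly if $p\nmid e$, and Frobenius-semilinearly if $p\mid e$. In the first case there are $p^2$ solutions for one $\kappa_p$ and one solution for the others. In the second there are always $p$. This proves the assertions about $I_\kappa$. It also gives
\[ \Delta_W(\theta)=\frac{D|n|}{4eI_\kappa}J(\theta), \]
where $J(\theta)$ is the Jacobian of $\gamma\mapsto\mf a(T)\mf o(\theta)(\gamma,\sigma\gamma)$.

The singular values of $\mf a(T)$ show that $J\ge T^{-2}$. Next, the form
\[ d\alpha_1\wedge d\bar\alpha_1\wedge(d\beta_1\wedge d\bar\beta_1-d\beta_2\wedge d\bar\beta_2) \]
is $H$-invariant. Evaluating it on the graph gives $J\gg|1-\det(\partial\beta_2/\partial\beta_1)|$, with the real $2\times2$ determinant. The coefficient of $\mf j$ in $a(\beta\mf j)b$ is $\alpha(a)\overline{\alpha(b)}\beta+\beta(a)\beta(b)\bar\beta$. So in both cases the determinant equals
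\[ \frac{|\alpha(a)\alpha(b)|^2-|\beta(a)\beta(b)|^2}{n^2}=1+\frac Bn. \]
Therefore $J\gg B/|n|$.

It remains to prove $\int J^{-1}d\theta\ll1$. We have
\[ J(\theta)^{-1}=\int\exp\big(-\pi\|\mf a(T)\mf o(\theta)(\gamma,\sigma\gamma)\|^2\big)\,d\gamma, \]
and the squared norm is at least $|\alpha_1|^2+\frac14T^2|e^{2i\theta}\beta_1-\beta_2|^2+\frac12T^{-2}|\beta_1|^2$. Integrating first in $\theta$ gives
\[ \int\frac{d\theta}{J(\theta)}\ll\iint\frac{e^{-\pi|\alpha_1|^2-\pi|\beta_1|^2/2T^2}}{T|\beta_1|}\,d\alpha_1\,d\beta_1\ll1.\qedhere \]
\end{proof}

Our first application is an average over Hecke translates. Let $2\le P\le k$, $m\in\{1,2\}$ and $L=P^m$. Let $\mc A$ be a set of numbers $p^m$, with $p\nmid D$ prime and $P\le p\le2P$. Let $\rho$ run over representatives of $R(\ell)/\Gamma$ for $\ell\in\mc A$, and put $h_\rho=\rho/\sqrt\ell$. With $Y=P^4$, define
\[ \Xi_T(x)=\int_{\{\theta\in[0,2\pi]\,:\,\hgt(\mf a(T)\mf o(\theta)x)>Y\}}\hgt(\mf a(T)\mf o(\theta)x)\,d\theta. \]

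\begin{lem}\label{cusp}
For $1\le T\le\sqrt k$,
\[ \sum_{\rho_1,\rho_2,\kappa}\Xi_T\big(x(h_{\rho_1},h_{\rho_2},\kappa)\big)\ll(kD)^\ep DLP. \]
\end{lem}

\begin{proof}
By Lemma~\ref{red}(b), at each $\theta$ in question the height is $O(1/\Delta_W(\theta))$ for some $W$. Then $\Delta_W(\theta)\ll1/Y$, so Lemma~\ref{covol} gives $B\le CD/Y$ and $|n|\ll kD$. By the same lemma, our sum is
\begin{equation}\label{Wsum}
\ll D^{1+\ep}\sum_{\rho_1,\rho_2}\ \sum_{\substack{W\\ B\le CD/Y,\ |n|\ll kD}}\frac e{|n|+B}.
\end{equation}
Fix $e$, and restrict to $N_1\le|n|<2N_1$ and $N_2\le|n|+B<2N_2$, where $N_1\le N_2$ are powers of $2$. Then $a$ and $b$ lie in the cone
\[ \mc K=\{\gamma:|\beta(\gamma)|^2\le u|N(\gamma)|\},\qquad u=\min(2N_2,CD/Y)/N_1. \]
Put $s(n)=|n|^{-1/2}\#(R(n)\cap\mc K)$ if $e\mid n$ and $0<|n|\le32N_1L^2$, and $s(n)=0$ otherwise. The elements counted have $\|\gamma\|^2\ll|n|N_2/N_1$ and $|\beta|^2\ll DL^2/Y\le D$. Lemma~\ref{count2}, applied dyadically, gives
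\[ \|s\|_2^2\ll(kD)^\ep\frac{N_2}{eN_1}. \]

Define $(\mf T_\ell s)(n)=\sum_{d\mid(\ell,n)}s(\ell n/d^2)$ and $\mf T=\sum_{\ell\in\mc A}\mf T_\ell$. On sequences supported in $0<|n|\le(kD)^{O(1)}$ we have
\begin{equation}\label{Tnorm}
\|\mf Ts\|_2^2\ll(kD)^\ep P\|s\|_2^2.
\end{equation}
Indeed, for the terms $d=1$, apply Cauchy--Schwarz over $\mc A$ and note that an integer $\ell n$ has $O(\log kD)$ divisors in $\mc A$. For $d>1$, each $n$ admits only $O(\log kD)$ pairs $(\ell,d)$, and $n\mapsto\ell n/d^2$ is injective for each pair.

By the Hecke relation, for $n$ in our range the number of pairs $(\rho,a_0)\in R(\ell)/\Gamma\times R(n)$ with $\rho a_0\in\mc K$ is $\sqrt{\ell|n|}\,(\mf T_\ell s)(n)$. The same holds for $a_0\bar\rho$, and the two operations can be composed. In view of the two cases in \eqref{ab}, our part of the double sum in \eqref{Wsum} is
\[ \ll\frac{eN_1L}{N_2}\big(\langle\mf T^2s,s\rangle+\|\mf Ts\|_2^2\big)\ll(kD)^\ep LP.\qedhere \]
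\end{proof}

The second application is a mean square over all translates. Put
\[ E^\sharp(x)=\sum_{0\ne w\in x}\|w\|^{-2}(1+\|w\|^2)^{-5}. \]

\begin{lem}\label{square}
For fixed $D$ and $K\ge2$,
\[ \int_{SL(2,\mf R)/\Gamma}\sum_\kappa\int_0^{2\pi}E^\sharp\big(\mf a(\sqrt K)\mf o(\theta)x(1,h,\kappa)\big)^2\,d\theta\,dh\ll_{D,\ep}K^\ep. \]
\end{lem}

\begin{proof}
Constants may now depend on $D$. Let $\mu$ be the length of a shortest nonzero vector of the lattice in the integrand, so that $\mu\gg K^{-1/2}$. Summing Lemma~\ref{red}(a) over dyadic radii gives $E^\sharp\ll\hgt\cdot\log K+\mu^{-2}$.

We have $\hgt\ll1/\Delta_W$ for some $W$. By Lemma~\ref{covol} this $W$ has $B\ll1$ and $|n|\ll K$. In both cases of \eqref{ab} we have $(a,b)=(ha_0,b_0)$, and so
\[ \int\frac{d\theta}{\Delta_W^2}\le\frac1{\min\Delta_W}\int\frac{d\theta}{\Delta_W}\ll\frac1{|n|\,(|\beta(ha_0)|^2+K^{-1})}. \]
Summing over $a_0$ and integrating over $h$ gives $O(K^\ep/|n|)$, by \eqref{unfold}. Summing next over $b_0$ gives $O(K^\ep)$, by \eqref{count1}. Thus $\hgt^2$ has mean $O(K^\ep)$.

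Suppose now that $\mu\le\rho$, where $\rho$ is less than a small constant. A shortest vector is isotropic, because $q$ is integral. It comes from some $(\gamma_1,\gamma_2)\in D^{-1}(R\oplus hR)$ with $|\alpha_i|\le\rho$ and $1\ll\nu\asymp|\beta_1|^2\ll K\rho^2$. The inequality $\sqrt K|e^{2i\theta}\beta_1-\beta_2|\ll\rho$ confines $\theta$ to a set of measure $O(\rho/\sqrt{K\nu})$. For $\nu\asymp U$ there are $O(U)$ choices of $\gamma_1$ by \eqref{count1}. For each of them there are on average $O(K^\ep\rho^2)$ choices of $\gamma_2$, by \eqref{unfold}. Summing over dyadic $U\ll K\rho^2$, we see that $\mu\le\rho$ on a set of measure $O(K^\ep\rho^4)$. So $\mu^{-4}$ also has mean $O(K^\ep)$.
\end{proof}

\section{Estimation of the circle integral}

In this section $k$ is large and all constants are absolute. We put
\begin{equation}\label{par}
P=k^{1/3995},\quad Y=P^4,\quad\eta=P^{-7},\quad X=\sqrt k,\quad T_j=k^{2^j/64}\ \ (0\le j\le5).
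\end{equation}
Thus $T_{j+1}=T_j^2$ and $T_5=X$. Let $\Phi$ be a smooth function on $\mc X$ whose derivatives of order at most $10$, in a fixed basis of the Lie algebra of $O(q)$, are bounded by $1$. This includes $|\Phi|\le1$.

\begin{prop}\label{circle}
Let $x\in\mc X$ contain $(\sqrt{\ell_1},0)$ and $(0,\sqrt{\ell_2})$, where $1\le\ell_i\le4P^2$. Put $x_j(\theta)=\mf a(X/T_j)\mf o(\theta)x$, and let $\mc E\subset\mf R/2\pi\mf Z$ be the set where $\hgt(x_j(\theta))>Y$ for some $j$. Then
\[ \int_0^{2\pi}\Phi(\mf a(X)\mf o(\theta)x)e^{2ik\theta}\,d\theta\ll\eta+\meas\mc E. \]
\end{prop}

Let $G\simeq O(3,3)$ be the subgroup of $O(q)$ fixing $(1,0)$ and $(0,1)$. It contains $H$. It acts on $V_1\oplus V_0\oplus V_{-1}$, where these three real planes have coordinates $\xi$, $(\operatorname{Im}\alpha_1,\operatorname{Im}\alpha_2)$ and $\zeta$. Write $g_{i,j}:V_j\to V_i$ for the blocks of $g\in G$. Conjugation by $\mf a(S)$ multiplies $g_{i,j}$ by $S^{i-j}$. For $S\ge1$ define
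\begin{align*}
\mc T(S)&=\{g\in G:g\text{ is bounded and }g_{\pm1,0}\ll1/S\},\\
\mc P(S)&=\{g\in G:g\text{ and }\mf a(S)g\mf a(S)^{-1}\text{ are bounded}\}.
\end{align*}
The constants in these definitions will be enlarged finitely many times. With that convention, both sets are closed under products and inverses. The set $\mc T(S)$ consists of the bounded elements that move the plane $V_0$ by $O(1/S)$, so it contains the bounded elements of $H$. We call $\mc T(S)x$ an \emph{$S$-tube} and $\mc P(S)x$ an \emph{$S$-cell}. Put
\[ I_T(x)=\int_0^1\Phi(\mf a(T)\mf u(y)x)e^{2iT^2y}\,dy. \]

\begin{lem}\label{sieve}
Let $0<\eta'\le1$, and let $Z$ be the set of points of a $T$-tube at which $|I_T|\ge\eta'$. Then $\mf a(T)^{-1}Z$ is covered by $O(\eta'^{-4}T^2)$ $T^2$-cells.
\end{lem}

\begin{proof}
After splitting the tube into $O(1)$ pieces, we need only consider points $gx$ with $g\in\mc T(T)$ close to $1$. The Lie algebra of $G$ is $\mathfrak v\oplus\mathfrak z\oplus\mathfrak h$. Here $\mathfrak v$ consists of the blocks $(\pm1,0)$ and $(0,\pm1)$, and $\mathfrak z=\mathfrak{sl}_2\oplus\mathfrak{so}(V_0)$ centralizes $H$. Accordingly write
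\[ g=\exp(v)zh,\qquad h=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in H. \]
Since $gV_0=\exp(v)V_0$, we have $v\ll1/T$.

For $0\le y\le1$ we have $\mf u(y)h=p\,\mf u(t)$, with $p$ bounded and lower triangular, and
\[ y=\psi_g(t)=\frac{at-b}{d-ct},\qquad\psi_g'(t)=(d-ct)^{-2}. \]
Here $t$ runs over an interval $J_g\subset[-1,2]$. It follows that $\mf a(T)\mf u(y)g=b_g(t)\mf a(T)\mf u(t)$, where
\[ b_g(t)=\exp\big(\operatorname{Ad}(\mf a(T)\mf u(y))v\big)\,z\,\mf a(T)p\,\mf a(T)^{-1} \]
is bounded and has bounded derivative.

Choose a fixed relatively compact open subset of $G$ that contains a neighbourhood of the closure of all the values $b_g(t)$. Let $\mc H$ be its Sobolev space of order $10$. As $\dim G=15$, evaluation at a point $b'$ is given by a vector $K_{b'}\in\mc H$, which is bounded and Lipschitz in $b'$ on compact subsets. Let $\phi(t)\in\mc H$ be the function $b'\mapsto\Phi(b'\mf a(T)\mf u(t)x)$. Its norm is bounded. In $L^2([-1,2];\mc H)$ we then have
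\[ I_T(gx)=\langle\phi,\Upsilon_g\rangle,\qquad
\Upsilon_g(t)=1_{J_g}(t)\,\psi_g'(t)\,e^{-2iT^2\psi_g(t)}K_{b_g(t)}. \]

For two elements $g_1,g_2$, the inner product $\langle\Upsilon_{g_1},\Upsilon_{g_2}\rangle$ is an integral over an interval. Its amplitude is bounded and Lipschitz, and its phase is $2T^2(\psi_{g_2}-\psi_{g_1})$. The derivative of $\psi_{g_2}-\psi_{g_1}$ is the linear function $(d_1-d_2)-(c_1-c_2)t$ times a factor $\asymp1$ with bounded derivative. Put $\Delta=|c_1-c_2|+|d_1-d_2|$. Discard the set where the linear function is at most $\Delta(T^2\Delta)^{-1/2}$ in absolute value, and integrate by parts on the rest. This gives
\[ \langle\Upsilon_{g_1},\Upsilon_{g_2}\rangle\ll(1+T^2\Delta)^{-1/2}\ll\big(1+T^2|c_1/d_1-c_2/d_2|\big)^{-1/2}. \]
Suppose that $J$ points of $Z$ have $T^{-2}$-separated values of $c/d$. Bombieri's form of Bessel's inequality gives
\[ J\eta'^2\le\|\phi\|^2\max_i\sum_j|\langle\Upsilon_{g_i},\Upsilon_{g_j}\rangle|\ll J^{1/2}. \]
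So on $Z$ the ratio $c/d$ lies in $O(\eta'^{-4})$ intervals of length $T^{-2}$.

Finally,
\[ h=\mf a(1/d)\,\mf u(bd)\begin{pmatrix}1&0\\c/d&1\end{pmatrix}. \]
If $g_1,g_2$ have the same values of $bd$ and $c/d$ up to $O(T^{-2})$, then $g_1g_2^{-1}$ stays bounded under conjugation by both $\mf a(T)$ and $\mf a(T)^{-1}$. In other words, $\mf a(T)^{-1}g_1g_2^{-1}\mf a(T)\in\mc P(T^2)$. Since $O(T^2)$ intervals suffice for $bd$, the lemma follows.
\end{proof}

For $0<\delta\le1$ consider the one-parameter subgroup
\[ \mf h_\delta(y)=\begin{pmatrix}\cos\delta y&\delta^{-1}\sin\delta y\\-\delta\sin\delta y&\cos\delta y\end{pmatrix}\in H. \]
For $|y|\le1$ it is bounded, and its upper right entry is $\asymp|y|$ in absolute value.

\begin{lem}\label{lines}
Let $\mc S$ be a union of $m$ $S$-cells. Let $0<\lambda\le1$, with $\lambda S$ sufficiently large. Let $Z$ be the set of $x$ with $\hgt(x)\ll Y$ and
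\[ \meas\{y\in[0,1]:\mf h_\delta(y)x\in\mc S\}\ge\lambda. \]
Then $Z$ is covered by $O(\lambda^{-6}Y^{12}m^2S^{-4})$ $S$-tubes.
\end{lem}

\begin{proof}
Write $\mf h=\mf h_\delta$ and $\mc S=\bigcup_{i\le m}\mc P(S)x_i$. An \emph{incidence} of $x\in Z$ at time $y$ is a pair $(i,g)$ with $x=gx_i$ and $\mf h(y)g\in\mc P(S)$. If the same incidence occurs at times $y$ and $y'$, then $\mf h(y-y')\in\mc P(S)$, so $y-y'\ll S^{-2}$. Hence $x$ has $\gg\lambda S^2$ distinct incidences at $S^{-2}$-separated times. They form $\gg\lambda^2S^4$ pairs $(i,g),(i',g')$ whose times satisfy $|y-y'|\gg\lambda$.

Give such a pair the \emph{label} $(i,i',g'^{-1}g)$. The last entry is bounded and maps $x_i$ to $x_{i'}$, and $\hgt(x_i)\ll Y$. By Lemma~\ref{red}(c) there are $O(m^2Y^6)$ labels in all. For a given $x$, a label arises from $O(Y^6)$ pairs, since $g$ determines $g'$. So every $x\in Z$ carries $\gg\lambda^2S^4Y^{-6}$ labels.

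We claim that the points carrying a given label lie in $O(\lambda^{-4})$ tubes. Fix one such point, and put $p=\mf h(y)g$, $p'=\mf h(y')g'$ and $t=y'-y$. Then $g'^{-1}g=p'^{-1}\mf h(t)p$. Mark the data of any other such point with tildes, and put $b=p\tilde p^{-1}$. We obtain
\[ b\in\mc P(S),\qquad\mf h(t)\,b\,\mf h(-\tilde t)=p'\tilde p'^{-1}\in\mc P(S),\qquad\tilde x=\mf h(-\tilde y)b^{-1}px_i. \]
Look at the $(1,0)$ blocks in the first two relations. As $H$ acts trivially on $V_0$ and $|t|\gg\lambda$, they give
\[ b_{1,0}\ll1/S,\qquad b_{-1,0}\ll1/(\lambda S). \]
So $bV_0$ is the graph of a map $V_0\to V_1\oplus V_{-1}$ whose two components obey the same bounds. The second component has four real parameters, so these planes fall into $O(\lambda^{-4})$ sets of diameter $O(1/S)$. If $b_1V_0$ and $b_2V_0$ are in the same set, then $b_1^{-1}b_2\in\mc T(S)$, and the corresponding points lie in one tube. This proves the claim.

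Choose a maximal subset $Z'\subset Z$ with no two points in a common tube, using the constant from the claim.Counting labels gives $|Z'|\lambda^2S^4Y^{-6}\ll\lambda^{-4}m^2Y^6$. After enlarging the constant, the tubes through $Z'$ cover $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{circle}]
Put $\delta_j=T_j^2/k$. Let $c_j(\theta)$ and $e_j(\theta)$ be the averages over $[\theta,\theta+\delta_j]$ of the integrand and of $1_{\mc E}$, respectively. Set $\tau_j=|c_j|-e_j\le1$. Since $\delta_j/\delta_{j+1}\le T_0^{-2}$,
\begin{equation}\label{sub}
\tau_{j+1}(\theta)\le\int_0^1\tau_j(\theta+y\delta_{j+1})\,dy+O(T_0^{-2}).
\end{equation}
Direct computation gives
\begin{equation}\label{shift}
x_j(\theta+y\delta_j)=\mf h_{\delta_j}(y)x_j(\theta),\qquad x_j(\theta)=\mf a(T_j)x_{j+1}(\theta).
\end{equation}
If $\tau_j(\theta)>0$, then $[\theta,\theta+\delta_j]$ is not contained in $\mc E$, and so $\hgt(x_j(\theta))\ll Y$. For $|t|\le k^{-1/2}$ we have $\mf a(X)\mf o(t)\mf a(X)^{-1}\mf u(-kt)=1+O(k^{-1/2})$. Hence
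\begin{equation}\label{horo}
|c_j(\theta)|=|I_{T_j}(x_j(\theta))|+O(k^{-1/2})\qquad(j\le4).
\end{equation}
The errors in \eqref{sub} and \eqref{horo} are $o(\eta)$.

Put $\eta_j=4^j\eta$ and $Z_j(\eta')=\{x_j(\theta):\tau_j(\theta)\ge\eta'\}$. Let $n_j$ be the least number of $T_j$-tubes covering $Z_j(\eta_j)$, with a suitable absolute constant at each level. We show that $n_5=0$.

\emph{The first scale.} By Lemma~\ref{red}(d), each point of $Z_0(\eta)$ is $gx'$, with $g\in O(q)$ bounded and $x'$ one of $O(\log^4k)$ lattices of height $O(Y)$. It contains $(\sqrt{\ell_1},0)$ and $(0,\sqrt{\ell_2})$, because $H$ fixes these vectors. Their preimages in $x'$ have length $O(P)$, so by Lemma~\ref{red}(a) they have $O((P^8Y)^2)$ possible values. Two points with the same $x'$ and the same preimages differ by a bounded element of $G$. The Grassmannian of planes in $\mf R^6$ has dimension $8$, so a bounded subset of $G$ is covered by $O(T_0^8)$ right translates of $\mc T(T_0)$. Therefore
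\[ n_0\ll P^{24}T_0^8\log^4k. \]

\emph{The recursion.} Suppose that $\tau_{j+1}(\theta)\ge\eta_{j+1}$. By \eqref{sub} there is $\eta'=2^i\eta_j\in[\eta_j,1]$ such that $\tau_j(\theta+y\delta_{j+1})\ge\eta'$ on a set of $y\in[0,1]$ of measure at least $\lambda\asymp\eta/(\eta'\log k)$. For these $y$, \eqref{shift} gives
\[ \mf h_{\delta_{j+1}}(y)x_{j+1}(\theta)\in\mf a(T_j)^{-1}Z_j(\eta'). \]
By \eqref{horo} and Lemma~\ref{sieve}, the set on the right is covered by $m\ll n_j\eta'^{-4}T_j^2$ $T_{j+1}$-cells. Apply Lemma~\ref{lines} with $S=T_{j+1}$, noting that $\lambda S\to\infty$. Summing over $\eta'$, we get
\[ n_{j+1}\ll\sum_{\eta'}\Big(\frac{\eta'\log k}\eta\Big)^6Y^{12}\eta'^{-8}n_j^2T_j^{-4}. \]
Thus $n_{j+1}\le Mn_j^2T_j^{-4}$ with $M\asymp\eta^{-8}Y^{12}\log^6k=P^{104}\log^6k$.

By induction, $Mn_j\le(Mn_0T_0^{-2j})^{2^j}$. Since $T_0^{64}=k$, it follows that
\[ n_5\le M^{31}(n_0T_0^{-10})^{32}\ll P^{31\cdot104+32\cdot24}k^{-1}(\log k)^{O(1)}=P^{-3}(\log k)^{O(1)}. \]
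So $n_5=0$ for large $k$, and $|c_5|\le\eta_5+e_5$ everywhere. Integrating over $\theta$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

We keep the parameters \eqref{par}. If $P\le C\log D$ for a large absolute constant $C$, then $k\ll D^\ep$ and the theorem follows from \eqref{KNS}. Otherwise $k$ is large, and there are $\gg P/\log P$ primes $p\nmid D$ in $[P,2P]$.

Fix $f\in\mc B_k$. As in \cite{is}, we use the relation $\lambda_f(p)^2-\lambda_f(p^2)=1$. It provides a set $\mc A$ as in Section~3, with $|\mc A|\gg P/\log P$ and $|\lambda_f(\ell)|\ge1/2$ for $\ell\in\mc A$. Put
\[ r_{\mc A}(n)=\sum_{\ell\in\mc A}\frac{\operatorname{sgn}\lambda_f(\ell)}{\sqrt\ell}\sum_{\rho\in R(\ell)/\Gamma}r_{h_\rho}(n). \]
For every eigenform we have $\sum_\rho F(h_\rho^{-1})=\sqrt\ell\,\lambda_f(\ell)F(1)$. So \eqref{berg} and Lemma~\ref{orth} give
\[ \Omega_f\,F(\iota\mf j)\overline{F(1)}\sum_{\ell\in\mc A}|\lambda_f(\ell)|
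=v_k\sum_{d\mid D}\sum_{n\ge1}\sqrt d\,\lambda_f(d)\frac{\lambda_f(n)}{\sqrt n}\,r_{\mc A}(dn)V_k(n/d). \]
By Cauchy--Schwarz and Deligne's bound,
\[ P^2|f(i)|^4\ll(kD)^\ep\sum_{d\mid D}\frac Dd\sum_{n\ge1}|r_{\mc A}(dn)|^2\,\omega\Big(\frac n{dk}\Big). \]
Here we have inserted the factor $D/d\ge1$ by positivity. Opening the square and using \eqref{pairs} and \eqref{glue}, we obtain
\begin{equation}\label{amp}
P^2|f(i)|^4\ll\frac{(kD)^\ep}L\sum_{\rho_1,\rho_2,\kappa}\big|\mc C\big(x(h_{\rho_1},h_{\rho_2},\kappa)\big)\big|,
\end{equation}
where
\[ \mc C(x)=\sum_{w\in x\cap\mc N}\Psi(w),\qquad\Psi(w)=\omega(\nu/k)\Big(\frac\nu{\beta_1\bar\beta_2}\Big)^k. \]

We now write $\mc C(x)$ as a circle integral. Fix smooth functions $\chi,\chi_1$. Let $\chi$ be supported in $[-1,1]$ with integral $1$. Let $0\le\chi_1\le1$ equal $1$ on $[0,1]$ and vanish on $[2,\infty)$. On $\mc N$ put $t=k(|\alpha_1|^2+|\alpha_2|^2)/\nu$. Since $|\beta_i|^2=\nu+|\alpha_i|^2$,
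\begin{equation}\label{decay}
\nu/|\beta_1\beta_2|\le(1+t/k)^{-1/2}.
\end{equation}
Hence $\Psi(w)\ll(1+\|w\|^2)^{-5}$ when $t\ge k^\ep$. Define
\[ \phi(\mf a(X)w)=\Psi(w)\,\chi(k\vartheta)\,\chi_1(tk^{-\ep}),\qquad E(x)=\sum_{w\in x\cap\mc N}\phi(w). \]
The rotation $\mf o(\theta)$ fixes $t$, adds $2\theta$ to $\vartheta$, and multiplies $\Psi$ by $e^{-2ik\theta}$. Therefore
\begin{equation}\label{Cint}
\mc C(x)=k\int_0^{2\pi}E(\mf a(X)\mf o(\theta)x)e^{2ik\theta}\,d\theta+O(\hgt(x)).
\end{equation}

To bound the derivatives of $\phi$ at $w=(\xi,\zeta,\alpha_1,\alpha_2)$, put $s_0=\xi/\zeta$ and $s_i=\alpha_i/\zeta$ for $i=1,2$. The vector $\mf a(X)^{-1}w$ has
\[ \frac\nu k=\frac{|\zeta|^2}2\Big(\Big|1+\frac{is_0}k\Big|^2-\frac{2|s_1|^2}k\Big),\qquad
\frac{\beta_1\bar\beta_2}k=\frac{|\zeta|^2}2\Big(1+\frac{is_0}k\Big)\Big(1+\frac{i\bar s_0}k\Big). \]
On the support of $\phi$ this vector has $|\beta_i|^2=\nu(1+O(k^{\ep-1}))$ and $|\vartheta|\le1/k$. So $s_0,s_1,s_2\ll k^\ep$. The displayed formulas show that $k\log(\nu/\beta_1\bar\beta_2)$, $k\vartheta$, $t$ and $\log(\nu/k|\zeta|^2)$ are smooth functions of the $s_i$, with derivatives $k^{O(\ep)}$. A linear vector field acts on the $s_i$ and on $\log\zeta$ with coefficients polynomial in $s_i$, $\bar s_i$ and $(\bar\zeta/\zeta)^{\pm1}$. After renaming $\ep$, the derivatives of $\phi$ along $O(q)$ of order at most $10$ are thus $O(k^\ep(1+\|w\|^2)^{-5})$. Those of $E$ are $O(k^\ep\hgt)$.

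It follows that $E\cdot\chi_1(\hgt/Y)$ is $O(k^\ep Y)$ times a function $\Phi$ as in Section~4. The lattices in \eqref{amp} contain $(\sqrt{\ell_1},0)$ and $(0,\sqrt{\ell_2})$, because $h_\rho\bar\rho=\sqrt\ell$. So Proposition~\ref{circle} applies. The remaining part of $E$ contributes $O(k^\ep\Xi_X(x))$ to the integral in \eqref{Cint}. Moreover $Y\meas\mc E\le\sum_j\Xi_{X/T_j}(x)$ and $\hgt(x)\le Y+\Xi_1(x)$. Hence
\[ \mc C(x)\ll k^{1+\ep}\Big(Y\eta+\Xi_X(x)+\sum_{j=0}^5\Xi_{X/T_j}(x)\Big). \]
The sum \eqref{amp} has $O(D^{1+\ep}P^2L^2)$ terms. Using Lemma~\ref{cusp} and $L\le P^2$, we conclude that
\[ P^2|f(i)|^4\ll(kD)^{1+\ep}\big(P^2LY\eta+P\big)\ll(kD)^{1+\ep}P. \]
The point was arbitrary, so $\|f\|_\infty\ll(kD)^{1/4+\ep}k^{-1/15980}$. This proves Theorem~\ref{thm1}.\qed

\section{Proof of Theorem~\ref{thm2}}

Here $D$ is fixed and $K$ is large. Multiply \eqref{berg} for $(1,dn)$ by the complex conjugate of \eqref{berg} for $(h,dn)$, and sum against $d\,V_k(n/d)$. By Lemma~\ref{orth} and \eqref{pairs},
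\begin{equation}\label{four}
\sum_{f\in\mc B_k}\Omega_f|F(1)|^2\,\overline{F(1)}F(h^{-1})=\frac{v_k^2}K\sum_{d\mid D}\frac1d\sum_{w\in\mc N\cap(R^{(d)}\oplus hR^{(d)})}U_k(w)e^{-ik\vartheta},
\end{equation}
where
\[ U_k(w)=\frac K\nu V_k(\nu)\Big(\frac\nu{|\beta_1\beta_2|}\Big)^k. \]
The functions $h\mapsto F(h^{-1})$ are orthonormal on $SL(2,\mf R)/\Gamma$. So the left side of \eqref{four} has mean square $\sum_f\Omega_f^2|f(i)|^6$, and
\begin{equation}\label{bessel}
\sum_{f\in\mc B_k}|f(i)|^6\ll K^\ep\sum_{d\mid D}\int\Big|\sum_wU_k(w)e^{-ik\vartheta}\Big|^2dh.
\end{equation}

Put $t=K(|\alpha_1|^2+|\alpha_2|^2)/\nu$. Lemma~\ref{orth} and \eqref{decay} give, for $K\le k\le2K$,
\[ |U_k(w)|+K|U_{k+2}(w)-U_k(w)|\ll U^*(w):=\frac K\nu\,\omega(\nu/K)(1+t)^{-20}. \]
For any summable coefficients $c(w)$, Parseval's identity for the function $\theta\mapsto\sum_{|\vartheta+2\theta|\le1/K}c(w)$ yields Gallagher's inequality
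\[ \sum_{K\le k\le2K}\Big|\sum_wc(w)e^{-ik\vartheta}\Big|^2\ll K^2\int_0^{2\pi}\Big(\sum_{|\vartheta+2\theta|\le1/K}|c(w)|\Big)^2d\theta, \]
angles being taken modulo $2\pi$. Write $U_k$ as its first value in the range plus a sum of differences, and use the triangle inequality in $\ell^2$. We find that the same bound holds for $c=U_k$ on the left and $U^*$ on the right.

Suppose that $|\vartheta+2\theta|\le1/K$, and put $w'=\mf a(\sqrt K)\mf o(\theta)w$. We have
\[ |\alpha_i|^2\le t\nu/K,\qquad|\beta_i|^2\le\nu(1+t),\qquad\big||\beta_1|-|\beta_2|\big|\le t\sqrt\nu/K. \]
These give $\|w'\|^2\ll(\nu/K)(1+t)^2$, whence
\[ U^*(w)\ll\|w'\|^{-2}(1+\|w'\|^2)^{-5}. \]
Every $w$ in \eqref{four} lies in some $x(1,h,\kappa)$. Summing \eqref{bessel} over $k$ and applying Lemma~\ref{square}, we obtain
\[ \sum_k\sum_{f\in\mc B_k}|f(i)|^6\ll K^{2+\ep}\int\sum_\kappa\int_0^{2\pi}E^\sharp\big(\mf a(\sqrt K)\mf o(\theta)x(1,h,\kappa)\big)^2d\theta\,dh\ll K^{2+\ep}. \]
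This is \eqref{sixth}.

Finally, the convexity bound for $f^3$, which has weight $3k$, gives $\|f\|_\infty^6\ll k\|f\|_6^6$. Integrating \eqref{sixth} over the surface, we get
\[ \sum_{K\le k\le2K}\ \sum_{f\in\mc B_k}\|f\|_\infty^6\ll K^{3+\ep}. \]
Hence only $O(K^{2-6\delta+\ep})$ forms have $\|f\|_\infty>k^{1/6+\delta}$.\qed

\begin{rmk}
The saving in Theorem~\ref{thm1} has not been optimized. It is small mainly because each step of the recursion squares the scale, and five steps are needed. The argument uses the oscillation of $e^{2ik\theta}$, so it gives no saving in $D$ for bounded $k$. We are also unable to prove \eqref{sixth} in a single weight with the bound $k^{1+\ep}$, which would give the exponent $1/6$ for every eigenform.
\end{rmk}

\end{document}
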